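# Idempotent cores without factorization systems, and cohomological localization without large cardinals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lucyshyn-Wright proved that an enriched monad has an idempotent core when the category has a proper factorization system and every morphism has a (dense, closed) factorization. We replace these hypotheses by a necessary and sufficient condition. We then prove existence theorems in categories with no proper factorization system, such as the stable homotopy category. There, under a weak diamond principle which holds when V = L, every double-dualization monad has an idempotent core. Hence V = L implies that all cohomological localizations of spectra and of spaces exist. This was previously known only from large cardinal axioms. In ZFC, we obtain a core for every enriched monad on such a category whose kernel is radical.

## 1. Introduction

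### Known results

Let 𝒱 be a closed symmetric monoidal category and (T, η, μ) a 𝒱-monad on a 𝒱-category ℬ. Write $\Sigma_T$ for the class of morphisms inverted by T. An object K is *T-complete* if ℬ(f, K) is invertible in 𝒱 for all $f\in\Sigma_T$. An *idempotent core* of T is an idempotent 𝒱-monad $\tilde T$ that inverts exactly $\Sigma_T$.

Given a 𝒱-prefactorization system with right class ℳ, a *T-closed embedding* is a member of ℳ that is right 𝒱-orthogonal to $\Sigma_T$. A morphism is *T-dense* if it is left 𝒱-orthogonal to all T-closed embeddings. The main theorem of [LW] extends results of Fakir [Fa] and Cassidy–Hébert–Kelly [CHK].

**Theorem [LW, 6.25].** *Suppose that ℬ has a 𝒱-proper 𝒱-factorization system with right class ℳ, and that every morphism factors as a T-dense morphism followed by a T-closed embedding. Then:*

1. *the core $\tilde T$ exists;*
2. *its reflective subcategory consists of the T-complete objects;*
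3. *$\eta_B\in ℳ$ for every T-complete B;*
4. *the components of $\tilde T\to T$ are T-closed embeddings;*
5. *the components of the unit of $\tilde T$ are T-dense;*
6. *every 𝒱-adjunction inducing T factors through this reflection, with conservative second left adjoint.*

The principal examples in [LW] are the double-dualization monads X ↦ hom(hom(X, E), E). On the stable homotopy category SH, a core of this monad is exactly a localization with respect to the cohomology theory $E^*$.

The theorem does not apply to SH, which has no proper factorization system. Indeed, epimorphisms and monomorphisms split in a triangulated category. Such a system would therefore give, for each f, some g with f = fgf. This fails for the degree 2 map of the sphere.

The existence of cohomological localizations has been open since Bousfield's work on the homological case in the 1970s. It has been deduced from each of the following:

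- Vopěnka's principle (Casacuberta–Scevenels–Smith [CSS]);
- a proper class of supercompact cardinals (Bagaria–Casacuberta–Mathias–Rosický [BCMR]);
- the weak Vopěnka principle, or just a proper class of $\Pi_3$-strong cardinals (Casacuberta–Gutiérrez [CG, §4]).

The last is the best result I know, and the problem is recorded as open in [BCHSZ, §2]. By [CG], the weak Vopěnka principle also gives localizations at arbitrary classes of maps, and so cores for all enriched monads on SH. In ZFC, cores exist for accessible monads on presentable ∞-categories ([Lu, 5.5.4.15–16]; see [Ya, §2]). Double-dualization monads need not be accessible.

### New results

The first result is the exact form of the theorem above. Its proof is short and formal.

**Theorem A.** *Let T be a 𝒱-monad on any 𝒱-category ℬ.*

*(i) T has an idempotent core if and only if each $\eta_B$ factors as $B\xrightarrow{\rho}K\xrightarrow{\iota}TB$ with K T-complete and $T\rho\circ\iota=\eta_K$.*

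*(ii) Let ℳ be the right class of a 𝒱-proper 𝒱-prefactorization system. Then conclusions 1–6 hold if and only if each unit $\eta_B$ factors as a T-dense morphism followed by a T-closed embedding.*

So the first factorization hypothesis of [LW] can be dropped, and the second is needed only for the units.

The main results concern categories where those hypotheses fail. Say that a triangulated category 𝒦 is of *countable type* if it is compactly generated and its compact objects have a skeleton 𝒞 with countably many objects and morphisms. Write [X, Y] for morphism groups. The *size* of X is $\aleph_0+\sum_{C\in 𝒞}|[C,X]|$. For a spectrum this is $\aleph_0+|\pi_*X|$.

A *tensor category of countable type* is such a 𝒦 with a closed symmetric monoidal structure for which ⊗ and hom are exact in each variable, the unit is compact, and compact objects are dualizable. We regard it as enriched in itself. Examples are SH, genuine G-spectra for a finite group G, and D(R) for a countable commutative ring R.

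For an infinite cardinal λ, let **WD(λ)** be the following form of the weak diamond principle of Devlin and Shelah [DS].

> Let κ > λ be regular and S ⊆ κ stationary. Let Z be a set of cardinality κ that is the union of a continuous chain $(Z_\alpha)_{\alpha<\kappa}$ of smaller sets. For any functions $c_\alpha:\mathcal P(Z_\alpha)\to\{0,1\}$, α ∈ S, there is d: S → {0,1} such that, for every Y ⊆ Z, the set $\{\alpha\in S: c_\alpha(Y\cap Z_\alpha)=d(\alpha)\}$ is stationary.

Clearly WD(λ) implies WD(λ′) for λ′ ≥ λ. If V = L, then $\diamondsuit_S$ holds for every stationary subset S of every uncountable regular cardinal [Je]. This gives WD(ℵ₀): let d(α) be the value of $c_\alpha$ on the α-th guess.

**Theorem B.** *Let 𝒦 be a tensor category of countable type and let E ∈ 𝒦 have size at most λ. Assume WD(λ). Then {X : hom(X, E) = 0} is generated, as a localizing subcategory, by its objects of size at most λ. The monad hom(hom(−, E), E) has an enriched idempotent core.*

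**Corollary.** *If WD(λ) holds for some λ, in particular if V = L, then $E^*$-localizations of spectra and of spaces exist for every spectrum E. Hence, if ZFC is consistent, so is ZFC together with "all cohomological localizations exist" and "there are no inaccessible cardinals".*

Thus the existence of cohomological localizations has no large cardinal strength at all. The last theorem needs no extra axiom and applies to every enriched monad.

**Theorem C (ZFC).** *Let T be an enriched monad on a tensor category of countable type. There are an idempotent enriched monad $T_0$ and a monad morphism $T_0\to T$ such that*

$$TX=0=TY\ \Longrightarrow\ T_0(X\otimes Y)=0 .$$

*If the kernel of T is radical, meaning that T(X ⊗ X) = 0 implies TX = 0, then $T_0$ is the idempotent core of T.*

I do not decide whether cohomological localizations exist in ZFC alone. Nor do I claim that WD(λ) follows from the earlier large cardinal hypotheses. The gains in Theorem B are the optimal consistency strength and the explicit bound λ.

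### Method and credit

Section 4 adapts Shelah's solution of the Whitehead problem in L [Sh], in the form developed for modules by Eklof and Trlifaj [ET]; see also [EM, GT]. Its singular case uses Hill's lemma and follows Hodges [Ho]. I include full proofs for the setting needed here.

Two observations connect that method to idempotent cores. First, Brown–Adams representability makes flat modules over 𝒞 behave like modules over a hereditary ring. Second, once Ext¹ vanishes on the factors of a filtration, the vanishing of Hom passes from the whole module to every factor.

## 2. Proof of Theorem A

We use the following formal facts from [LW]. None of them needs a factorization hypothesis.

- A morphism f lies in $\Sigma_T$ if and only if ℬ(f, TB) is invertible for all B. In particular, each TB is T-complete. Every left adjoint inducing T inverts exactly $\Sigma_T$ [LW, 3.10, 4.13].
- The core exists if and only if the T-complete objects are 𝒱-reflective. Conclusions 2 and 6 then hold [LW, 4.15].
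- An idempotent 𝒱-monad admits a morphism to T if and only if its reflective subcategory contains every TB. The component at B is then the unique extension of $\eta_B$ along the reflection [LW, 4.7, 4.9].

**(i)** Given such a factorization, $\mu_B\circ T\iota$ is inverse to Tρ, since

$$\mu_B\circ T\iota\circ T\rho=\mu_B\circ T\eta_B=1,\qquad T\rho\circ\mu_B\circ T\iota=\mu_K\circ T(T\rho\circ\iota)=\mu_K\circ T\eta_K=1 .$$

So $\rho\in\Sigma_T$. Hence ρ is a 𝒱-reflection of B onto the T-complete objects, and the core exists.

Conversely, suppose the core exists and let ρ: B → K be its unit. Then Tρ is invertible, and $\iota=(T\rho)^{-1}\eta_K$ has the required properties.

**(ii)** Conclusions 4 and 5 give the stated factorization.

Conversely, let $\eta_B=\iota\rho$, with ρ: B → K T-dense and ι a T-closed embedding. For $f\in\Sigma_T$, the map ℬ(f, K) is a pullback of the isomorphism ℬ(f, TB). So K is T-complete.

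We now argue as in [CHK] and [LW, 6.17]. The map Tρ has the retraction $\mu_B\circ T\iota$, so it lies in ℳ by properness [LW, 2.3.3]. It is a map between T-complete objects, so it is right 𝒱-orthogonal to $\Sigma_T$. Thus Tρ is a T-closed embedding.

Since ρ is T-dense, the square $T\rho\circ\eta_B=\eta_K\circ\rho$ has a diagonal d: K → TB. The proof of (i), applied to ρ and d, shows that ρ is the reflection. This gives 1, 2, 5 and 6. The map ι extends $\eta_B$ along ρ, which gives 4. If B is T-complete, then ρ is invertible, so $\eta_B=\iota\rho\in ℳ$. This is 3. ∎

## 3. Triangulated preliminaries

Let 𝒦 be triangulated of countable type. For a class 𝒮 of objects, Loc(𝒮) is the localizing subcategory it generates. Put

$$𝒮^\perp=\{Z:[\Sigma^nS,Z]=0\text{ for all }S\in 𝒮,\ n\in\mathbb Z\},$$

and define ${}^\perp 𝒮$ dually.

A *module* is an additive functor $𝒞^{op}\to\mathrm{Ab}$. Its *elements* are the elements of its values, and its size |M| is ℵ₀ plus the number of its elements. Free modules are direct sums of representables. Each object X gives a module $hX=[-,X]|_{𝒞}$. A map f is *phantom* if hf = 0.

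We use the following published results.

**(T1)** For a set 𝒮, each X lies in an exact triangle X′ → X → X″ → ΣX′ with X′ ∈ Loc(𝒮) and $X''\in 𝒮^\perp$. Consequently $\mathrm{Loc}(𝒮)={}^\perp(𝒮^\perp)$. See [Kr, §§4.9, 5, 7.2].

**(T2)** A module is flat if and only if it is isomorphic to some hX. Every flat module has projective dimension at most 1.

**(T3)** There is an exact sequence

$$0\to \mathrm{Ext}^1(h\Sigma X,hY)\to[X,Y]\to \mathrm{Hom}(hX,hY)\to0,$$

and the composite of two phantom maps is zero.

Statements (T2) and (T3) are Brown–Adams representability and its standard consequences. They use the countability of 𝒞. See [Ne] and [Be, §11], and [CS] for spectra.

**(T4)** If H: 𝒦 → Ab is homological and preserves coproducts, then $H(Y)=\mathrm{colim}_{D\to Y}H(D)$, with D ranging over 𝒞 [HPS, §2.3].

By (T3), an isomorphism hX ≅ hY lifts to a map X → Y, and this map is invertible. So the objects of size at most λ form a set up to isomorphism. Since Σ induces an autoequivalence of the category of modules, (T3) also gives

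$$X\in{}^\perp\{Z\}\iff \mathrm{Hom}(hX,h\Sigma^nZ)=0=\mathrm{Ext}^1(hX,h\Sigma^nZ)\ \text{ for all }n. \tag{3.1}$$

A submodule A of a flat module M is *pure* if M/A is flat. We use the usual facts about purity.

- A pure submodule of M is flat.
- If A ⊆ B are both pure in M, then A is pure in B.
- The union of a chain of pure submodules is pure.
- For infinite ν, every set of at most ν elements lies in a pure submodule of size at most ν. (Close it under solutions of finite linear systems; 𝒞 is countable.)

A *filtration* of M is a continuous well-ordered chain of submodules $(M_\alpha)_{\alpha\le\sigma}$ with $M_0=0$ and $M_\sigma=M$. Its *factors* are the modules $M_{\alpha+1}/M_\alpha$. Each of the following properties passes from the factors to M: flatness, the vanishing of Hom(−, N), and the vanishing of Ext¹(−, N). The last is Eklof's lemma [EM, Ch. XII].

**Lemma 3.1.** *If hX has a filtration with factors $hQ_\alpha$, then $X\in\mathrm{Loc}\{Q_\alpha\}$.*

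*Proof.* Let $Z\in\{Q_\alpha\}^\perp$. By (3.1), $\mathrm{Hom}(-,h\Sigma^nZ)$ and $\mathrm{Ext}^1(-,h\Sigma^nZ)$ vanish on all factors, hence on hX. So $X\in{}^\perp\{Z\}$. Now apply (T1). ∎

**Lemma 3.2.** *Let T be an enriched monad on a tensor category of countable type, and put ker T = {X : TX = 0}.*

*(a) ker T is a localizing tensor ideal, and $f\in\Sigma_T$ if and only if the cone of f lies in ker T.*

*(b) Let 𝒮 be a set such that Loc(𝒮) is a tensor ideal contained in ker T. Then there are an idempotent enriched monad $T_0$ with $\ker T_0=\mathrm{Loc}(𝒮)$ and a monad morphism $T_0\to T$. If Loc(𝒮) = ker T, then $T_0$ is the core of T.*

*Proof.* (a) By Section 2, $f\in\Sigma_T$ if and only if hom(cone f, TY) = 0 for all Y. The action of T on morphisms is obtained by applying [1, −] to maps hom(X, Y) → hom(TX, TY). So T is additive and T0 = 0. Taking f to be 0 → X, we find

$$\ker T=\{X:\hom(X,TY)=0\text{ for all }Y\}.$$

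Both assertions follow.

(b) For A ∈ Loc(𝒮), $Z\in 𝒮^\perp$ and any Y, we have [Y, hom(A, Z)] = [Y ⊗ A, Z] = 0. So hom(A, Z) = 0. The maps X → X″ of (T1) are therefore enriched reflections onto $𝒮^\perp$.

The resulting idempotent monad $T_0$ has kernel Loc(𝒮). Every TY lies in $𝒮^\perp$, so there is a morphism $T_0\to T$. If the two kernels agree, then $T_0$ and T invert the same maps by (a). ∎

## 4. Filtrations from weak diamond

Throughout this section assume WD(λ). Fix a set 𝒩 of at most λ modules, each of size at most λ, and put

$$𝒲=\{M\text{ flat}:\mathrm{Ext}^1(M,N)=0\text{ for all }N\in 𝒩\}.$$

A module with a filtration whose factors lie in 𝒲 itself lies in 𝒲. Moreover:

**(W)** *If M ∈ 𝒲 and A is pure in M, then A ∈ 𝒲.*

Indeed, Ext¹(M, N) → Ext¹(A, N) → Ext²(M/A, N) is exact, and the last group vanishes by (T2).

Call a filtration *good* if its factors lie in 𝒲 and have size at most λ.

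**Proposition 4.1.** *Every M ∈ 𝒲 has a good filtration.*

The proof uses two lemmas.

**Lemma 4.2.** *Let κ > λ be regular. Let M ∈ 𝒲 be the union of a continuous chain $(M_\alpha)_{\alpha<\kappa}$ of pure submodules of size less than κ. Then $\{\alpha:M_{\alpha+1}/M_\alpha\notin 𝒲\}$ is not stationary.*

*Proof.* We may replace $M_0$ by 0. Suppose the set is stationary. The factors are flat and |𝒩| < κ. So for some N ∈ 𝒩 the set

$$S=\{\alpha:\mathrm{Ext}^1(M_{\alpha+1}/M_\alpha,N)\ne0\}$$

is stationary.

Choose free modules $P_\alpha$ of size less than κ with surjections $P_\alpha\to M_{\alpha+1}$. Put $F_\alpha=\bigoplus_{\beta<\alpha}P_\beta$ and $F=\bigoplus_{\beta<\kappa}P_\beta$. Let R be the kernel of F → M, and put $R_\alpha=R\cap F_\alpha$. Since $F_\alpha$ maps onto $M_\alpha$, there are exact sequences

$$0\to R_{\alpha+1}/R_\alpha\to P_\alpha\to M_{\alpha+1}/M_\alpha\to0 .$$

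By (T2), the left term is projective. So $R_{\alpha+1}=R_\alpha\oplus U_\alpha$ for some $U_\alpha$, and $R=\bigoplus_\alpha U_\alpha$.

Write the inclusion $U_\alpha\to F_\alpha\oplus P_\alpha$ as $(a_\alpha,b_\alpha)$. Then $b_\alpha$ is injective with cokernel $M_{\alpha+1}/M_\alpha$. For α ∈ S we can therefore choose $u_\alpha:U_\alpha\to N$ that does not factor through $b_\alpha$.

For α ∈ S and a homomorphism $g:F_\alpha\to N$, put $c_\alpha(g)=1$ if $ga_\alpha$ factors through $b_\alpha$, and $c_\alpha(g)=0$ otherwise. Identify homomorphisms with their graphs in the set $Z_\alpha=F_\alpha\times N$, and give all other subsets of $Z_\alpha$ the value 0. Let d be supplied by WD(λ).

Define u: R → N on $U_\alpha$ to be $d(\alpha)u_\alpha$ if α ∈ S, and 0 otherwise. Since Ext¹(M, N) = 0, u extends to g: F → N. Choose α ∈ S with $c_\alpha(g|_{F_\alpha})=d(\alpha)$. We have

$$d(\alpha)\,u_\alpha=ga_\alpha+gb_\alpha .$$

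If d(α) = 1, then $ga_\alpha$ factors through $b_\alpha$. Hence so does $u_\alpha$, a contradiction. If d(α) = 0, then $ga_\alpha=-gb_\alpha$ factors through $b_\alpha$. Hence $c_\alpha(g|_{F_\alpha})=1$, again a contradiction. ∎

Next let $(A_\alpha)_{\alpha\le\sigma}$ be a good filtration of a module A. Choose submodules $G_\alpha$ of size at most λ with $A_{\alpha+1}=A_\alpha+G_\alpha$. For I ⊆ σ put $G(I)=\sum_{\alpha\in I}G_\alpha$, so that $A_\alpha=G(\alpha)$. Call I *closed* if $G_\alpha\cap A_\alpha\subseteq G(I\cap\alpha)$ for all α ∈ I. Unions of closed sets are closed.

**Lemma 4.3 (Hill).** *(a) For ν ≥ λ, every set of at most ν elements of A lies in G(I) for some closed I with |I| ≤ ν.*

*(b) If I is closed, then A/G(I) has a good filtration.*

*Proof.* (a) Each element of A lies in G(J) for some finite J. Each $G_\alpha\cap A_\alpha$ lies in G(J) for some J ⊆ α with |J| ≤ λ. Close off in ω steps.

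(b) We first show that $G(I)\cap A_\alpha=G(I\cap\alpha)$. Write a nonzero $x\in G(I)\cap A_\alpha$ as a finite sum of elements $x_\beta\in G_\beta$ with β ∈ I, with the largest index γ as small as possible. If γ ≥ α, then $x_\gamma\in G_\gamma\cap A_\gamma\subseteq G(I\cap\gamma)$, contradicting minimality. So γ < α, as required.

The modules $(A_\alpha+G(I))/G(I)$ form a filtration of A/G(I). By the modular law, its α-th factor is

$$A_{\alpha+1}\big/\big(A_\alpha+G(I\cap(\alpha+1))\big).$$

This is 0 if α ∈ I, and $A_{\alpha+1}/A_\alpha$ otherwise. ∎

*Proof of Proposition 4.1.* We use induction on κ = |M|. The case κ ≤ λ is trivial.

**Regular κ > λ.** Write M as the union of a continuous chain $(M_\alpha)_{\alpha<\kappa}$ of pure submodules of size less than κ. Let S be the set of α for which $M_\beta/M_\alpha\notin 𝒲$ for some β > α. By (W), if β witnesses α ∈ S, then so does every larger β.

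Let $(\gamma_i)_{i<\kappa}$ enumerate the club of those γ such that every α ∈ S ∩ γ has a witness below γ. If $\gamma_i\in S$, then $M_{\gamma_{i+1}}/M_{\gamma_i}\notin 𝒲$. By Lemma 4.2, the set $\{i:\gamma_i\in S\}$ is not stationary. Hence some club D ⊆ κ misses S.

The chain consisting of 0, the $M_\gamma$ for γ ∈ D, and M is a filtration. Its factors have size less than κ. They lie in 𝒲: the first by (W), and the others because D misses S. By induction, the filtration refines to a good one.

**Singular κ > λ.** Let λ ≤ ν < κ. Call a pure submodule A of M *ν-firm* if |A| ≤ ν and B/A ∈ 𝒲 for every pure submodule B ⊇ A of M with |B| ≤ ν.

*Every set of at most ν elements lies in a ν-firm submodule.* Otherwise we could build a continuous chain of length ν⁺ of pure submodules of size at most ν, all containing the set, with no successive quotient in 𝒲. Its union is pure in M, so it lies in 𝒲 by (W). This contradicts Lemma 4.2.

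Put τ = cf κ. Choose a continuous strictly increasing sequence of cardinals $(\nu_i)_{i<\tau}$ with supremum κ and $\nu_0\ge\lambda+\tau$. Enumerate the elements of M as $(m_\xi)_{\xi<\kappa}$. By recursion on n < ω we choose, for all i < τ:

- a $\nu_i$-firm submodule $A_i^n$;
- an enumeration $(a^n_{i,\xi})_{\xi<\nu_i}$ of its elements, with repetitions allowed;
- a good filtration of $A_i^n$, with submodules $G_\alpha$ as in Lemma 4.3.

Let $A_i^0$ contain $m_\xi$ for all $\xi<\nu_i$. It has a good filtration by (W) and induction.

Given stage n, apply Lemma 4.3(a) to the filtration of $A_{i+1}^n$. This gives a closed set $I_i^n$ of cardinality at most $\nu_i$ with

$$A_i^n\cap A_{i+1}^n\subseteq H_i^n:=G(I_i^n).$$

Choose a $\nu_i$-firm submodule $A_i^{n+1}$ that contains $H_i^n$ and all the elements

$$a^n_{j,\xi}\qquad(j<\tau,\ \ \xi<\min(\nu_i,\nu_j)). \tag{4.1}$$

In particular it contains $A_i^n$. Since $A_i^n$ is $\nu_i$-firm, $A_i^{n+1}/A_i^n$ lies in 𝒲, and by induction it has a good filtration. Use this to extend the filtration of $A_i^n$ to one of $A_i^{n+1}$, keeping the $G_\alpha$ already chosen. This completes the recursion.

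Put $B_i=\bigcup_nA_i^n$. The chosen filtrations combine into a good filtration of $B_i$.

By (4.1), $B_j\subseteq B_i$ for j < i. If i is a limit and $\xi<\nu_i$, then $\xi<\nu_j$ for some j < i, so $a^n_{i,\xi}\in B_j$. Hence $(B_i)_{i<\tau}$ is a continuous chain. Its union is M.

Every element of $B_i$ lies in $A_i^n\cap A_{i+1}^n$ for large n, and each $H_i^n$ lies in $B_i$. Therefore

$$B_i=\sum_nH_i^n=G\Big(\bigcup_nI_i^n\Big),$$

computed in the filtration of $B_{i+1}$. The set $\bigcup_nI_i^n$ is closed for that filtration. By Lemma 4.3(b), $B_{i+1}/B_i$ has a good filtration. Concatenating these filtrations, after that of $B_0$, gives a good filtration of M. ∎

## 5. Proof of Theorem B and the Corollary

The main step needs no tensor product.

**Theorem 5.1.** *Assume WD(λ). Let 𝒦 be triangulated of countable type, and let ℰ be a set of at most λ objects, each of size at most λ. Then ${}^\perp ℰ$ is generated, as a localizing subcategory, by its objects of size at most λ.*

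*Proof.* Apply Section 4 with $𝒩=\{h\Sigma^nE:E\in ℰ,\ n\in\mathbb Z\}$. Let $X\in{}^\perp ℰ$ and M = hX. By (3.1), M ∈ 𝒲 and Hom(M, N) = 0 for all N ∈ 𝒩. By Proposition 4.1, M has a good filtration $(M_\alpha)$.

The module $M/M_{\alpha+1}$ is filtered by the remaining factors, so it lies in 𝒲. For N ∈ 𝒩, both outer terms of the exact sequence

$$\mathrm{Hom}(M,N)\to\mathrm{Hom}(M_{\alpha+1},N)\to\mathrm{Ext}^1(M/M_{\alpha+1},N)$$

therefore vanish. So $\mathrm{Hom}(M_{\alpha+1},N)=0$, and hence $\mathrm{Hom}(M_{\alpha+1}/M_\alpha,N)=0$.

By (T2), $M_{\alpha+1}/M_\alpha\cong hQ_\alpha$ for an object $Q_\alpha$ of size at most λ. Both $\mathrm{Hom}(hQ_\alpha,N)$ and $\mathrm{Ext}^1(hQ_\alpha,N)$ vanish for all N ∈ 𝒩. So $Q_\alpha\in{}^\perp ℰ$ by (3.1). Finally, $X\in\mathrm{Loc}\{Q_\alpha\}$ by Lemma 3.1. ∎

*Proof of Theorem B.* Let ℰ = {hom(C, E) : C ∈ 𝒞}. This set is countable. Its members have size at most λ, because [D, hom(C, E)] = [D ⊗ C, E] and D ⊗ C is compact for D ∈ 𝒞.

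Since [X, hom(C, E)] = [C, hom(X, E)] and the compact objects generate,

$${}^\perp ℰ=\{X:\hom(X,E)=0\}.$$

Theorem 5.1 gives the first assertion.

The double-dualization monad T inverts the same maps as the left adjoint hom(−, E) that induces it. So $\ker T={}^\perp ℰ$, and this is generated by a set. Lemma 3.2(b) gives the core. ∎

*Proof of the Corollary.* Given E, enlarge λ so that $|\pi_*E|\le\lambda$. Theorem B gives the $E^*$-localization of spectra. It also gives a set 𝒮, which we may take closed under $\Sigma^{\pm1}$, such that Loc(𝒮) is the class of $E^*$-acyclic spectra.

For spaces we use two facts about presentable ∞-categories [Lu, 5.5.4.15–16].

- The strongly saturated class generated by a set of maps is the class of local equivalences for that set. It is exactly the class inverted by a localization functor.
- The preimage of such a class under a colimit-preserving functor between presentable ∞-categories is again such a class.

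In spectra, the local objects for the maps Q → 0, with Q ∈ 𝒮, form $𝒮^\perp$. By (T1), the local equivalences are the maps with cofibre in Loc(𝒮), that is, the $E^*$-equivalences. Their preimage under $\Sigma^\infty_+$ is the class of $E^*$-equivalences of spaces. So this class is exactly the class inverted by a localization of spaces.

For the consistency statement, pass to L. If L has an inaccessible cardinal, pass further to $L_\kappa$ for the least such κ. The resulting model satisfies ZFC and V = L and has no inaccessible cardinals. ∎

## 6. Proof of Theorem C

This section is in ZFC. Call an object *countable* if it has size ℵ₀. Step 2 below uses phantom maps in the manner of Mathew's descent argument for countable faithfully flat algebras [Ma, §3].

**Theorem 6.1.** *Let 𝒜 be a localizing tensor ideal in a tensor category of countable type. Let $𝒜_0$ be the localizing subcategory generated by the countable objects of 𝒜. Then $𝒜_0$ is a tensor ideal, and $X\otimes Y\in 𝒜_0$ for all X, Y ∈ 𝒜. If Q ⊗ Q ∈ 𝒜 implies Q ∈ 𝒜 for every Q, then $𝒜=𝒜_0$.*

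*Proof.* **Step 1: tensor products.** For C ∈ 𝒞, (T4) and duality give

$$[C,X\otimes Y]\cong\mathop{\mathrm{colim}}_{D\to Y}\,[C\otimes D^\vee,X],$$

naturally in X. It follows that a tensor product of countable objects is countable. It also follows that φ ⊗ Y is phantom whenever φ is. By (T3), the tensor product of two phantom maps is therefore zero.

If Q ∈ 𝒜 is countable and C is compact, then C ⊗ Q is a countable object of 𝒜. The compact objects generate, and ⊗ is exact and preserves coproducts. So $𝒜_0$ is a tensor ideal.

**Step 2: submodules.** *If hU and hU′ embed in hX and hX′, where X, X′ ∈ 𝒜, then U ⊗ U′ ∈ 𝒜.*

By (T3), the embeddings lift to maps U → X and U′ → X′. Their fibres φ: P → U and φ′: P′ → U′ are phantom, with cones X and X′.

The maps φ ⊗ U′ and P ⊗ φ′ have cones in 𝒜, since 𝒜 is an ideal. By the octahedral axiom, so does their composite φ ⊗ φ′. This composite is zero by Step 1. So U ⊗ U′ is a direct summand of its cone, and lies in 𝒜.

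**Step 3: filtrations.** Let X ∈ 𝒜. The flat module hX has a filtration $(M_\alpha)$ by pure submodules with countable factors. To build it, at each successor step take the preimage of a nonzero countable pure submodule of $hX/M_\alpha$.

By (T2) and (T3), we may write $M_\alpha\cong hX_\alpha$ and lift each inclusion to a map $X_\alpha\to X_{\alpha+1}$. Its cone $Q_\alpha$ satisfies $hQ_\alpha\cong M_{\alpha+1}/M_\alpha$. So $Q_\alpha$ is countable, and $X\in\mathrm{Loc}\{Q_\alpha\}$ by Lemma 3.1.

For Y ∈ 𝒜, construct objects $Y_\beta$ and cones $Q'_\beta$ in the same way. By Step 2, all $X_\alpha\otimes Y_\beta$ lie in 𝒜. Taking cones in each variable gives $Q_\alpha\otimes Q'_\beta\in 𝒜$. These objects are countable, so

$$X\otimes Y\in\mathrm{Loc}\{Q_\alpha\otimes Q'_\beta\}\subseteq 𝒜_0 .$$

Finally take Y = X, with the same choices. Then $Q_\alpha\otimes Q_\alpha\in 𝒜$. Under the last hypothesis of the theorem, each $Q_\alpha$ lies in 𝒜, so $X\in 𝒜_0$. ∎

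Theorem C follows by taking 𝒜 = ker T and applying Lemma 3.2(b) to $𝒜_0$. ∎
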